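\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Directed Subset Feedback Vertex Set is Solvable\\ in Almost Single-Exponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The directed subset feedback vertex set problem asks whether $k$ vertices of a digraph $G$ can meet all cycles that pass through a given vertex set $S$. The fastest algorithm known so far runs in $k^{O(k^2)}|G|^{O(1)}$ time, and it has been open whether the problem can be solved in $2^{O(k\log k)}|G|^{O(1)}$ time, as its special case $S=V(G)$ can. We show that it can, by giving a deterministic $2^{O(k\log^* k)}|G|^{O(1)}$-time algorithm. Under the Exponential Time Hypothesis, the exponent is optimal up to the iterated logarithm $\log^* k$. The same bound holds for deleting $k$ vertices so that no strong component contains a member of a fixed finite family of rooted digraphs. The algorithm does not use shadow removal. It starts from an idea of Xiao and Nagamochi: a small cut has few possible small intersections with a given vertex set. We prove a directed, online form of their lemma. We use it both to locate the solution and to replace the enumeration of all orders of the terminals by a recursion of depth $O(\log^* k)$.

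\medskip\noindent
\textbf{Keywords:} FPT; Important Cuts; Feedback Sets; Directed Graphs
\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{feedback vertex set} of a digraph is a set of vertices that meets every directed cycle. Finding a small one is among the basic problems of parameterized algorithms. In the \emph{subset} version, studied by Even, Naor, Schieber and Sudan~\cite{ENSS98}, only the cycles through some specified vertices have to be destroyed. This version is the subject of the paper.

\noindent\rule{\linewidth}{0.2mm}
\textsc{directed subset feedback vertex set}, or \textsc{subset dfvs} (with parameter: $k$)\\
\textbf{Instance:} A digraph $G=(V,E)$, a set $S\subseteq V$ and an integer $k\geq 0$.\\
\textbf{Question:} Is there a set $X\subseteq V$ with $|X|\leq k$ such that no directed cycle of $G-X$ contains a vertex of $S$?\\
\rule{\linewidth}{0.2mm}

The case $S=V$, called \textsc{dfvs}, was solved in $2^{O(k\log k)}|G|^{O(1)}$ time in 2008~\cite{CLLOR08}. The general case is also fixed-parameter tractable (FPT)~\cite{CCHM15}, but the best bound we know of is $k^{O(k^2)}|G|^{O(1)}$~\cite{Chu26}. This leaves open whether the subset version can be solved within the classical bound for \textsc{dfvs}. We answer this question with a bound that is smaller still.

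\begin{theorem}\label{th:main}
\textsc{subset dfvs} can be solved deterministically in $2^{O(k\log^* k)}|G|^{O(1)}$ time. The same holds if $S$ is a set of arcs, if arcs are deleted instead of vertices, or both.
\end{theorem}

The problem contains \textsc{vertex cover}, so the Exponential Time Hypothesis rules out $2^{o(k)}|G|^{O(1)}$ time~\cite{IPZ01}. The only gap left in the exponent is the factor $\log^* k$, which we do not remove.

We prove Theorem~\ref{th:main} through a more general problem. A digraph is \emph{rooted} if one of its vertices, called a \emph{root}, has a directed path to each of the others.

\noindent\rule{\linewidth}{0.2mm}
\textsc{rooted obstruction deletion} (with parameter: $k$)\\
\textbf{Instance:} A digraph $G=(V,E)$ with positive integer arc costs, an integer $k\geq 0$, and a list $\mathcal{F}$ of rooted subgraphs of $G$, called \emph{obstructions}, each with at least one and at most $h$ arcs.\\
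\textbf{Question:} Is there a set $X\subseteq E$ of cost at most $k$ such that no obstruction is a subgraph of a strong component of $G-X$?\\
\rule{\linewidth}{0.2mm}

\begin{theorem}\label{th:general}
\textsc{rooted obstruction deletion} can be solved deterministically in time
$2^{O(k\log^* k+k\log h)}(|G|+|\mathcal{F}|)^{O(1)}$.
\end{theorem}

\begin{corollary}\label{cor:hfree}
Let $\mathcal{H}$ be a fixed finite family of rooted digraphs, each with at least two vertices. In $2^{O(k\log^* k)}|G|^{O(1)}$ time one can decide whether at most $k$ vertices can be deleted from a digraph $G$ so that no strong component has a subgraph isomorphic to a member of $\mathcal{H}$.
\end{corollary}

\subsection{Related work}

Chen, Liu, Lu, O'Sullivan and Razgon~\cite{CLLOR08} solved \textsc{dfvs} in $4^k k!\,|G|^{O(1)}$ time. Their algorithm tries every order of a known feedback vertex set of size $k+1$, and then branches on important cuts. Xiong and Xiao~\cite{XX25} reduced the parameter dependence to $2^{o(k)}k!$. In undirected graphs, the subset problem is FPT~\cite{CPPW13} and can be solved in $4^k|G|^{O(1)}$ time~\cite{IWY16}.

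Chitnis, Cygan, Hajiaghayi and Marx~\cite{CCHM15} solved \textsc{subset dfvs} in $2^{O(k^3)}|G|^{O(1)}$ time. They used the shadow removal technique of Marx and Razgon~\cite{MR14}. Chu, Liu, Lokshtanov, Peng, Tian and Xiao~\cite{Chu26} obtained the bound $k^{O(k^2)}|G|^{O(1)}$ by making shadow removal cheaper.

G\"oke, Marx and Mnich~\cite{GMM22} studied deletion to digraphs whose strong components are small or have out-degree at most one. Neogi, Ramanujan, Saurabh and Sharma~\cite{NRSS20} introduced the problem in Corollary~\ref{cor:hfree} and solved it in $2^{O(k^3\log k)}|G|^{O(1)}$ time, again by shadow removal. For the two problems of~\cite{GMM22} they also gave faster algorithms that avoid shadow removal.

\subsection{Our methods}

Our starting point is a lemma that Xiao and Nagamochi~\cite{XN18} proved for the bounded-degree cut problem. Consider the minimal $(A,B)$-cuts of size at most $k$ in an undirected graph whose $A$-side contains at most $\ell$ vertices of a set $C$. There may be very many such cuts. They showed by important cuts~\cite{M06,CLL09} that there are only $2^{O(k+\ell)}$ candidates for the intersection of the $A$-side with $C$. In other words, this intersection can be described in $O(k+\ell)$ bits.

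We prove a form of this lemma for digraphs in which the vertices of the intersection are reported one at a time, and $C$ may shrink between two reports. The bits for the cut are spent only once. Jansen, de~Kroon and W{\l}odarczyk~\cite{JKW23} used a related flow-based analysis to enumerate secluded subgraphs of undirected graphs.

By iterative compression~\cite{RSV04}, we may assume that we know a set $T$ of at most $k+1$ \emph{terminals} whose removal solves the instance. Let $X$ be the unknown solution. As in~\cite{CLLOR08}, we take the graph apart, beginning at the sinks of $G-X$. The lemma is used for two purposes.

First, call a terminal $x$ ``easy'' if all terminals that it reaches in $G-X$ lie in its own strong component. The lemma reports an obstruction whose root is reachable from $x$. This obstruction contains either an arc of $X$ or a vertex that $X$ separates from all terminals, and in both cases we can delete some arcs. We then ask for the next obstruction. Since the lemma is online, the whole process takes a number of bits that is linear, for fixed $h$, in the part of $X$ that it disposes of. This replaces shadow removal.

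Second, we have to find the easy terminals. Naming each of them among $q$ terminals would take $q\log q$ bits in total. We name a terminal only when it reaches more than $\log q$ terminals, so that these can pay for its name. We choose one that reaches as few as possible, and the lemma tells us which terminals it reaches. Each of them that lies outside its strong component reaches at most $\log q$ terminals, and we handle those recursively. The recursion has depth $O(\log^* k)$, and each level takes $O(k)$ bits. Thresholds that differ exponentially from level to level are familiar from the spanning tree algorithm of Fredman and Tarjan~\cite{FT87}.

Section~\ref{sec:prelim} fixes notation and recalls properties of minimum cuts. Section~\ref{sec:candidate} proves the lemmas on candidate sets. Section~\ref{sec:easy} treats an easy terminal. Section~\ref{sec:recursion} reduces the general case to the easy one and proves the theorems. Section~\ref{sec:conclusion} discusses what remains open.

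\section{Preliminaries}\label{sec:prelim}

Digraphs may have parallel arcs, and all paths are directed. The total cost of an arc set $Y$ is $c(Y)$. For a digraph $H$ and a set $Z\subseteq V(H)$, let $\delta_H(Z)$ be the set of arcs leaving $Z$, and let $d_H(Z)\triangleq c(\delta_H(Z))$. We omit $H$ when it is clear. The function $d$ is submodular:
\[ d(U\cup Z)+d(U\cap Z)\leq d(U)+d(Z). \]
We say that a set $R$ is \emph{spanned} by $A$ if $A\subseteq R$ and every vertex of $R$ is reachable from $A$ in $H[R]$.

Logarithms have base $2$. For positive integers we have $\log^* 1=0$, and $\log^* q=1+\log^*\lceil\log q\rceil$ for $q\geq 2$. In asymptotic bounds we assume $k\geq 2$.

\begin{definition}[\textbf{$(A,B)$-cuts}]
Let $A$ and $B$ be disjoint, possibly empty, vertex sets of $H$. An \emph{$(A,B)$-cut} is a set $Z$ with $A\subseteq Z\subseteq V(H)\setminus B$. Let $\lambda(A,B)$ be the least value of $d(Z)$ over all $(A,B)$-cuts. A cut with this value is \emph{minimum}. Let $p(A,B)$ be the total cost of the arcs from $A$ to $B$, and let
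\[ \Phi(A,B)\triangleq\lambda(A,B)+p(A,B). \]
\end{definition}

By submodularity, the minimum $(A,B)$-cuts are closed under union and intersection. Hence there is a unique \emph{largest} one, and a maximum flow computation finds it. Neither $\lambda$ nor $p$ decreases when $A$ or $B$ grows. Every $(A,B)$-cut $U$ satisfies $\lambda(A,B)\leq d(U)$ and $p(A,B)\leq d(U)$, and so
\begin{equation}\label{eq:phi}
0\leq\Phi(A,B)\leq 2d(U).
\end{equation}
The following facts are standard.

\begin{lemma}\label{lem:cuts}
Let $A$ and $B$ be disjoint vertex sets.\\
{\rm (i)} If $Z$ is a minimum $(A,B)$-cut and $U$ is any $(A,B)$-cut, then $d(U\cup Z)\leq d(U)$.\\
{\rm (ii)} If $Z$ is the largest minimum $(A,B)$-cut and $v\notin Z\cup B$, then $\lambda(Z\cup\{v\},B)>\lambda(A,B)$.\\
{\rm (iii)} If $C\cap A=\emptyset$ and $\lambda(A,B\cup C)>\lambda(A,B)$, then $\lambda(A,B\cup\{v\})>\lambda(A,B)$ for some $v\in C\setminus B$.
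\end{lemma}
\begin{proof}
(i) The set $U\cap Z$ is an $(A,B)$-cut, so $d(U\cap Z)\geq d(Z)$. Now apply submodularity.

(ii) A $(Z\cup\{v\},B)$-cut is an $(A,B)$-cut that is not contained in $Z$, so it is not minimum.

(iii) Otherwise each vertex of $C$ is avoided by some minimum $(A,B)$-cut. The intersection of these cuts is a minimum $(A,B)$-cut that avoids $C$, a contradiction.
\end{proof}

We describe branching by means of \emph{advice}. A procedure with advice is a deterministic procedure that may read the next bit of a given binary string. It stops with failure if the string runs out or an instruction cannot be carried out. All other choices are made by a fixed rule. Each of our procedures takes polynomial time between two reads. Running it on all strings of length $b$ therefore lists at most $2^b$ candidate outputs, in $2^b$ times polynomial time. The list contains every output that the procedure can produce by reading at most $b$ bits.

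\section{Candidate Sets in Digraphs}\label{sec:candidate}

In this section $R$ is a vertex set that the procedures do not know. The first lemma is the usual branching on important cuts~\cite{M06,CLL09}. We include a proof because the second lemma builds on it.

\begin{lemma}\label{lem:cover}
There is a procedure $\textsc{Cover}(H,A,C)$ with the following property. Let $R$ be spanned by $A$ and disjoint from $C$. Then for some advice, the procedure reads at most $2d(R)$ bits and returns a set $Z$ with $R\subseteq Z$, $Z\cap C=\emptyset$ and $d(Z)\leq d(R)$.
\end{lemma}
\begin{proof}
Set $B:=C$ and repeat the following round. Replace $A$ by the largest minimum $(A,B)$-cut. If all arcs leaving $A$ end in $B$, return $A$. Otherwise choose an arc leaving $A$ whose head $v$ is not in $B$, and read a bit. Add $v$ to $A$ if the bit is $1$, and to $B$ if it is $0$.

To define the advice, we maintain an $(A,B)$-cut $U\supseteq R$ with $d(U)\leq d(R)$. Initially $U=R$. When $A$ is replaced by a minimum cut, we add that cut to $U$. By Lemma~\ref{lem:cuts}(i), this does not increase $d(U)$. We give the bit $1$ exactly when $v\in U$, so $U$ remains an $(A,B)$-cut.

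A bit $1$ increases $\lambda(A,B)$ by Lemma~\ref{lem:cuts}(ii), and a bit $0$ increases $p(A,B)$. By~\eqref{eq:phi}, at most $2d(R)$ bits are read. At the end, $d(A)=p(A,B)\leq d(U)\leq d(R)$. A path in $H[R]$ that starts in $A$ cannot leave $A$, since $R\cap B=\emptyset$. Hence $R\subseteq A$.
\end{proof}

The next lemma is our main tool. A \emph{search} is started on a digraph $H$ and a vertex $x$, and then answers \emph{requests} $C_1\supseteq C_2\supseteq\cdots$, which are subsets of $V(H)$. A request may depend on the earlier answers. The digraph of a search never changes.

\begin{lemma}\label{lem:search}
There is a search with the following property. Let $R$ be spanned by $\{x\}$, and suppose that every request meets $R$. Then for some advice, the search answers each request $C_i$ with a vertex of $C_i\cap R$, and it reads at most $4d(R)+2r$ bits in total for the first $r$ requests.
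\end{lemma}
\begin{proof}
The search keeps two disjoint sets $A$ and $B$ from one request to the next. Initially $A=\{x\}$ and $B=\emptyset$. On a request $C$, it performs rounds until it has answered. Each round executes the first applicable case below.
\begin{enumerate}
\item[(a)] $A\cap C\neq\emptyset$. Answer with a vertex of $A\cap C$.
\item[(b)] $\lambda(A,B\cup C)>\lambda(A,B)$. Choose $v\in C\setminus B$ as in Lemma~\ref{lem:cuts}(iii) and read a bit. Answer with $v$ if the bit is $1$, and add $v$ to $B$ if it is $0$.
\item[(c)] $\lambda(A,B\cup C)=\lambda(A,B)$. Replace $A$ by the largest minimum $(A,B\cup C)$-cut $Z$. Choose an arc leaving $Z$ whose head $v$ is not in $B$, and read a bit. Add $v$ to $A$ if the bit is $1$, and to $B$ if it is $0$.
\end{enumerate}

To define the advice, we maintain an $(A,B)$-cut $U$ such that
\begin{equation}\label{eq:inv}
R\subseteq U,\qquad d(U)\leq d(R),\qquad U\cap C\subseteq R,
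\end{equation}
where $C$ is the current request. Initially $U=R$. Passing to a smaller request preserves~\eqref{eq:inv}.

In case (c), we replace $U$ by $U\cup Z$ before the bit is read. The set $Z$ is a minimum $(A,B)$-cut, because $d(Z)=\lambda(A,B\cup C)=\lambda(A,B)$, and it avoids $C$. Hence~\eqref{eq:inv} is preserved by Lemma~\ref{lem:cuts}(i). An arc as required in (c) exists: a path in $H[R]$ from $x$ to $C\cap R$ must leave $Z$, and it avoids $B$.

In both (b) and (c), we give the bit $1$ exactly when $v\in U$. Thus $U$ remains an $(A,B)$-cut. Every answer lies in $U\cap C$, and hence in $R$.

It remains to count the bits. Call a round \emph{productive} if it answers a request or increases $\Phi(A,B)$. Since $\Phi(A,B)$ never decreases, \eqref{eq:phi} shows that there are at most $2d(R)+r$ productive rounds. Rounds of cases (a) and (b) are productive. So is a round of case (c) with bit $0$, because it increases $p(A,B)$.

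Consider an unproductive round. It is of case (c) with bit $1$, and it leaves $\lambda(A,B)$ unchanged. If $v\in C$, then the next round is of case (a). If $v\notin C$, then $\lambda(A,B\cup C)$ has increased by Lemma~\ref{lem:cuts}(ii), so the next round is of case (b). Thus each unproductive round is followed by a productive one. There are at most $4d(R)+2r$ rounds, and each reads at most one bit.
\end{proof}

A special case is the directed analogue of the candidate set lemma of~\cite{XN18}.

\begin{lemma}\label{lem:trace}
There is a procedure $\textsc{Trace}(H,x,C)$ with the following property. Let $R$ be spanned by $\{x\}$. Then for some advice, the procedure reads at most $4d(R)+3|R\cap C|+1$ bits and returns $R\cap C$.
\end{lemma}
\begin{proof}
Start a search on $H$ and $x$. Let $C'$ be the set of vertices of $C$ not reported so far. Read a bit that tells whether $C'$ meets $R$. If it does, request $C'$ and repeat. Otherwise return the reported vertices. The bound follows from Lemma~\ref{lem:search} with $r=|R\cap C|$.
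\end{proof}

\section{Solving an Easy Case}\label{sec:easy}

Fix an instance of \textsc{rooted obstruction deletion}, and fix one root for each obstruction. An arc set $Y$ is a \emph{solution} if no obstruction is a subgraph of a strong component of $G-Y$. Until Section~\ref{sec:proofs}, we are also given a nonempty set $T\subseteq V$ of \emph{terminals} such that
\begin{equation}\label{eq:T}
\text{no obstruction is a subgraph of a strong component of $G-T$.}
\end{equation}

The algorithm maintains a \emph{current graph} $H$ and an arc set $Y$. Initially $H=G$ and $Y=\emptyset$. Let $T(H)\triangleq T\cap V(H)$, and let $\mathrm{Root}(H)$ be the set of roots of those obstructions that are subgraphs of $H$. A set $Z\subseteq V(H)$ is \emph{safe} if it is disjoint from $T(H)$ or disjoint from $\mathrm{Root}(H)$. The pair $(H,Y)$ is changed only by two kinds of \emph{steps}:
\begin{itemize}
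\item[-] \emph{deleting an arc} $e$ of $H$: add $e$ to $Y$ and set $H:=H-e$;
\item[-] \emph{removing a safe set} $Z$: add $\delta_H(Z)$ to $Y$ and set $H:=H-Z$.
\end{itemize}

\begin{lemma}\label{lem:sound}
If a sequence of steps removes all vertices, then the resulting set $Y$ is a solution.
\end{lemma}
\begin{proof}
Suppose that an obstruction $F$ is a subgraph of a strong component $K$ of $G-Y$. Let $Z$ be the first removed set that meets $K$, and let $H$ be the current graph just before its removal. All vertices of $K$ are in $H$. So are all arcs of $K$, since they are not in $Y$. As $\delta_H(Z)\subseteq Y$ and $K$ is strongly connected, we have $V(K)\subseteq Z$.

Now $F$ is a subgraph of $H$ with its root in $Z$. Since $Z$ is safe, it contains no terminal. Thus $K$ is a strongly connected subgraph of $G-T$ that contains $F$, contrary to~\eqref{eq:T}.
\end{proof}

For the analysis, fix a solution $X$ with $c(X)\leq k$, and let
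\[ \kappa(H)\triangleq c(X\cap E(H)). \]
A step is \emph{correct} if it increases $c(Y)$ by no more than it decreases $\kappa(H)$. In particular, deleting an arc is correct exactly when the arc is in $X$. If all steps are correct, then $c(Y)\leq k$.

Let $R_H(A)$ be the set of vertices reachable from $A$ in $H-X$, and write $R_H(x)$ for $R_H(\{x\})$. This set is spanned by $A$, and all arcs of $H$ leaving it are in $X$. Let $D_H(x)$ be the set of vertices of $R_H(x)$ that cannot reach $x$ in $H-X$. Then $R_H(x)\setminus D_H(x)$ is the vertex set of the strong component of $x$ in $H-X$, and no arc of $H-X$ leaves $D_H(x)$.

\begin{lemma}\label{lem:remove}
Let $A\subseteq V(H)$, and let $C$ be $T(H)$ or $\mathrm{Root}(H)$. Suppose that $R=R_H(A)$ is disjoint from $C$. Then for some advice, $\textsc{Cover}(H,A,C)$ reads at most $2d_H(R)$ bits and returns a safe set $Z\supseteq R$. Removing $Z$ is correct and decreases $\kappa(H)$ by at least $d_H(R)$.
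\end{lemma}
\begin{proof}
Take $Z$ from Lemma~\ref{lem:cover}. It avoids $C$, so it is safe. Its removal increases $c(Y)$ by $d_H(Z)\leq d_H(R)$. The arcs of $\delta_H(R)$ belong to $X$ and have their tails in $Z$, so they all disappear from $H$.
\end{proof}

\begin{definition}[\textbf{easy pairs}]
Let the current graph $H$ be obtained from an earlier current graph $H_0$ by correct steps, and let $x\in V(H_0)$. The pair $(H_0,x)$ is \emph{easy} for $H$ if no terminal of $D_{H_0}(x)$ is left in $H$.
\end{definition}

The vertex $x$ itself need not be left in $H$. An obstruction has at most $h$ arcs and $h+1$ vertices, so one of its arcs or vertices can be specified with $\beta\triangleq\lceil\log(2h+1)\rceil$ bits.

\begin{lemma}\label{lem:finish}
There is a procedure $\textsc{Finish}(H_0,x)$ with the following property. Suppose that it is called with current graph $H_1$, and that $(H_0,x)$ is easy for $H_1$. Then for some advice, it performs only correct steps and ends with a graph $H_2$ that has no vertex of $R_{H_0}(x)$. It reads at most
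\[ 2+5\Delta_0+(5+\beta)\Delta_1 \]
bits, where $\Delta_0=\kappa(H_0)-\kappa(H_2)$ and $\Delta_1=\kappa(H_1)-\kappa(H_2)$.
\end{lemma}
\begin{proof}
Let $R=R_{H_0}(x)$ and $D=D_{H_0}(x)$. The procedure starts one search on a stored copy of $H_0$ and the vertex $x$. It then works as follows, where $H$ always denotes the current graph.
\begin{enumerate}
\item Remove the set of all vertices that have no path to a terminal in $H$.
\item Read a bit that tells whether $\mathrm{Root}(H)$ meets $R$. If it does not, go to line~5.
\item Request $\mathrm{Root}(H)$ from the search, and let $a$ be the answer. Choose an obstruction $F\subseteq H$ with root $a$.
\item Read $\beta$ bits that specify an arc or a vertex of $F$. If it is an arc, delete it. If it is a vertex $b$, remove the set returned by $\textsc{Cover}(H,\{b\},T(H))$. Go to line~1.
\item Let $N$ consist of $x$ and the heads of all arcs added to $Y$ since the current graph was $H_0$. Read one bit for each vertex of $N$ to obtain $A=N\cap R\cap V(H)$. Remove the set returned by $\textsc{Cover}(H,A,\mathrm{Root}(H))$.
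\end{enumerate}

The set in line~1 contains no terminal, and no arc leaves it. Hence it is safe and its removal is correct. Afterwards, every vertex of $H$ has a path to a terminal. The sets $\mathrm{Root}(H)$ shrink as $H$ does, so Lemma~\ref{lem:search} applies to the requests in line~3 and gives $a\in R$.

We now define the advice in line~4. If $F$ has an arc in $X$, we specify that arc. Otherwise $F$ is a subgraph of $H_0-X$. Its root is in $R$, so $V(F)\subseteq R$. Since $X$ is a solution, $F$ is not contained in a strong component of $H_0-X$. Hence $F$ has a vertex $b\in D$, and we specify $b$. No arc of $H_0-X$ leaves $D$, so $R_H(b)\subseteq D\cap V(H)$. This set has no terminal because the pair is easy, and therefore Lemma~\ref{lem:remove} applies. Moreover, $b$ has a path to a terminal in $H$, so $d_H(R_H(b))\geq 1$.

In both cases, the step in line~4 is correct and decreases $\kappa(H)$ by at least one. Hence line~5 is reached.

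We claim that $R_H(A)=R\cap V(H)$ in line~5. The left side is contained in the right side, since $A\subseteq R$ and no arc of $H_0-X$ leaves $R$. Conversely, let $z\in R\cap V(H)$, and let $W$ be a path from $x$ to $z$ in $H_0-X$. All individually deleted arcs are in $X$, so none of them is on $W$. If all vertices of $W$ are still in $H$, then $x\in A$ and $z\in R_H(A)$. Otherwise let $u$ be the last vertex of $W$ that is not in $H$, and let $v$ be its successor. The arc of $W$ from $u$ to $v$ was added to $Y$ when $u$ was removed. Hence $v\in A$, and the part of $W$ from $v$ to $z$ lies in $H-X$. This proves the claim.

By line~2, the set $R_H(A)$ avoids $\mathrm{Root}(H)$. By Lemma~\ref{lem:remove}, the last step is correct and removes all that is left of $R$.

Finally we count the bits. Let $r\leq\Delta_1$ be the number of executions of line~4. The arcs of $\delta_{H_0}(R)$ are in $X$ and are not in $H_2$, so $d_{H_0}(R)\leq\Delta_0$. Since all steps are correct, $|N|\leq 1+\Delta_0$. Line~2 reads $r+1$ bits, and the search reads at most $4\Delta_0+2r$. The specifications in line~4 take $\beta r$ bits, and the set $A$ takes $|N|$ bits. By Lemma~\ref{lem:remove}, the calls of \textsc{Cover} read at most $2\Delta_1$ bits together. The sum is at most $2+5\Delta_0+(5+\beta)\Delta_1$.
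\end{proof}

\section{Reducing to Easy Cases}\label{sec:recursion}

For a terminal $x$ of the current graph $H$, let $Q_H(x)\triangleq R_H(x)\cap T$. As long as $x$ stays in the graph, this set can only shrink. Since no arc of $H-X$ leaves $D_H(x)$, we have
\begin{equation}\label{eq:below}
Q_H(y)\subseteq D_H(x)\cap T\subseteq Q_H(x)\setminus\{x\}
\qquad\text{for every } y\in D_H(x)\cap T.
\end{equation}

\subsection{Removing the Vertices Reachable from a Terminal}

The procedure $\textsc{Clear}(x)$ takes a terminal $x$ of the current graph. It first removes the terminals that prevent $x$ from being easy.
\begin{enumerate}
\item Let $H_0$ be the current graph. Obtain $Q=Q_{H_0}(x)$ from $\textsc{Trace}(H_0,x,T(H_0))$.
\item Read one bit for each vertex of $Q$ to obtain $P=D_{H_0}(x)\cap T$.
\item While $P\cap V(H)\neq\emptyset$, do the following. Read a \emph{flag} bit. If it is $0$, let $y$ be the first vertex of $P\cap V(H)$ in a fixed order of $T$. If it is $1$, read $\lceil\log|Q|\rceil$ bits that \emph{name} a vertex $y\in P\cap V(H)$. Call $\textsc{Clear}(y)$.
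\item Call $\textsc{Finish}(H_0,x)$.
\end{enumerate}
The \emph{size} of the call is $q=|Q|\geq 1$. We write $\Delta_0$ for the decrease of $\kappa(H)$ during the whole call, and $\Delta_1$ for its decrease during line~4.

\begin{lemma}\label{lem:clear}
For any choice of flags and valid names, the remaining advice can be chosen so that $\textsc{Clear}(x)$ terminates, performs only correct steps, and removes all of $R_{H_0}(x)$. Not counting names and bits read in recursive calls, it reads at most
\[ 8q+9\Delta_0+(5+\beta)\Delta_1 \]
bits.
\end{lemma}
\begin{proof}
We use induction on $q$. By~\eqref{eq:below}, every recursive call has size less than $q$. Each such call performs only correct steps and removes its own vertex $y$. Hence the loop ends after at most $q$ iterations. The pair $(H_0,x)$ is then easy, and Lemma~\ref{lem:finish} gives the first assertion.

Since all of $R_{H_0}(x)$ is removed, $d_{H_0}(R_{H_0}(x))\leq\Delta_0$. By Lemma~\ref{lem:trace}, line~1 reads at most $4\Delta_0+3q+1$ bits. Line~2 and the flags take at most $2q$ bits. Adding the bound of Lemma~\ref{lem:finish} gives $3+5q+9\Delta_0+(5+\beta)\Delta_1$. The lemma follows because $q\geq 1$.
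\end{proof}

\subsection{Choosing the Next Terminal}

The main algorithm calls \textsc{Clear} on the first terminal of the current graph, as long as there is one. It then removes the set of all remaining vertices. This set is safe and no arc leaves it, so the last step is correct.

A call of \textsc{Clear} is \emph{named} if it was made with flag $1$. All other calls, including those of the main algorithm, are \emph{ordinary}. We choose flags and names by two rules.
\begin{itemize}
\item[(R1)] In an ordinary call of size $q$, say that $y\in P\cap V(H)$ is \emph{heavy} if $|Q_H(y)|>\lceil\log q\rceil$. If there is a heavy vertex, give flag $1$ and name a heavy vertex $y$ with the least value of $|Q_H(y)|$. Otherwise give flag $0$.
\item[(R2)] In a named call, always give flag $0$.
\end{itemize}

\begin{lemma}\label{lem:depth}
Under {\rm (R1)} and {\rm (R2)}, a chain of nested calls of \textsc{Clear} has at most $2(\log^*|T|+1)$ members. The number of bits in the name of a named call is less than the size of that call.
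\end{lemma}
\begin{proof}
The second assertion is the definition of a heavy vertex.

For the first, consider an ordinary call of size $q$. If $q=1$, then $P=\emptyset$ and there is no recursive call. Suppose $q\geq 2$, and let $w=\lceil\log q\rceil$. The call gives flag $0$ only when no vertex is heavy. Hence each of its ordinary children has size at most $w$.

Now consider a named child $\textsc{Clear}(y)$, started with current graph $H$. By (R2), its children are ordinary calls $\textsc{Clear}(z)$ with $z\in D_H(y)\cap T$. Such a vertex $z$ is in $P\cap V(H)$, because $Q_H(y)\subseteq Q_{H_0}(y)\subseteq P$ by~\eqref{eq:below}. Again by~\eqref{eq:below}, we have $|Q_H(z)|<|Q_H(y)|$. By the choice of $y$, the vertex $z$ was not heavy, that is, $|Q_H(z)|\leq w$. This set can only shrink before $\textsc{Clear}(z)$ starts, so that call also has size at most $w$.

Thus, from one ordinary call of a chain to the next, the value of $\log^*$ of the size drops by at least one. A chain has at most $\log^*|T|+1$ ordinary calls, and every named call has an ordinary parent.
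\end{proof}

\begin{lemma}\label{lem:total}
Suppose that $T$ satisfies~\eqref{eq:T} and that a solution of cost at most $k$ exists. Then for some advice of length at most
\[ 18(|T|+k)(\log^*|T|+1)+(5+\beta)k, \]
the main algorithm returns a solution of cost at most $k$.
\end{lemma}
\begin{proof}
Use (R1), (R2) and the advice of Lemma~\ref{lem:clear}. All steps are correct and all vertices are removed. Hence $c(Y)\leq k$, and $Y$ is a solution by Lemma~\ref{lem:sound}.

Charge each name to the call that it starts. By Lemmas~\ref{lem:clear} and~\ref{lem:depth}, a call is charged at most $9(q+\Delta_0)+(5+\beta)\Delta_1$ bits.

The calls at one depth of the recursion run during disjoint time intervals. A call of size $q$ removes at least $q$ terminals during its interval. Hence the sizes of these calls sum to at most $|T|$, and their values $\Delta_0$ sum to at most $k$. By Lemma~\ref{lem:depth}, there are at most $2(\log^*|T|+1)$ depths.

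The executions of \textsc{Finish} are pairwise disjoint in time, whatever their depths. Hence the values $\Delta_1$ sum to at most $k$ over all calls. The bound follows.
\end{proof}

\subsection{Completing the Proofs}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{th:general}]
We use iterative compression. Let $e_1,\ldots,e_m$ be the arcs of $G$, and let $G_i=(V,\{e_1,\ldots,e_i\})$. The obstructions of $G_i$ are the members of $\mathcal{F}$ that are subgraphs of $G_i$. Every obstruction has an arc, so the empty set is a solution for $G_0$.

Suppose that we have a solution $X_{i-1}$ of cost at most $k$ for $G_{i-1}$. Let $T$ be the set of heads of the arcs in $X_{i-1}\cup\{e_i\}$. Then $1\leq|T|\leq k+1$. The graph $G_i-T$ is a subgraph of $G_{i-1}-X_{i-1}$, so $T$ satisfies~\eqref{eq:T} for $G_i$.

Run the main algorithm on $G_i$ with every string of the length given in Lemma~\ref{lem:total}, which is $O(k\log^* k+k\log h)$. Test each output in polynomial time. If some output is a solution of cost at most $k$, take it as $X_i$. Otherwise $G_i$ has no such solution, by Lemma~\ref{lem:total}. In that case $G$ has none either, since a solution for $G$ restricts to a solution for $G_i$.
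\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main} and Corollary~\ref{cor:hfree}]
Construct a digraph $G'$ as follows. Replace each vertex $v$ by a \emph{vertex arc} $(v^-,v^+)$, and each arc $(u,v)$ by an arc $(u^+,v^-)$. For vertex deletion, give cost $1$ to the vertex arcs and cost $k+1$ to the others. For arc deletion, exchange these costs. Then the arc sets of $G'$ of cost at most $k$ correspond to the permitted deletion sets of $G$, and the cycles of $G'$ correspond to those of $G$.

For Theorem~\ref{th:main}, take one obstruction for each element of $S$, consisting of the corresponding arc of $G'$. An arc belongs to a strong component if and only if it lies on a cycle. Hence Theorem~\ref{th:general} with $h=1$ gives the result.

For Corollary~\ref{cor:hfree}, list the polynomially many subgraphs $F$ of $G$ that are isomorphic to a member of $\mathcal{H}$. Let $F'$ be the subgraph of $G'$ formed by the arcs that correspond to the vertices and arcs of $F$. If $a$ is a root of $F$, then $a^-$ is a root of $F'$. Since $F$ has at least two vertices, it lies in a strong component after a vertex deletion if and only if $F'$ does after the corresponding arc deletion. Apply Theorem~\ref{th:general} with the obstructions $F'$, for which $h$ is a constant.
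\end{proof}

\section{Concluding Remarks}\label{sec:conclusion}

We have reduced the parameter dependence for \textsc{subset dfvs} from $k^{O(k^2)}$ to $2^{O(k\log^* k)}$. The algorithm is deterministic and uses polynomial space, and its only nontrivial subroutine is maximum flow. A single lemma on candidate sets replaces both shadow removal and the enumeration of the orders of the terminals.

We have not obtained a $2^{O(k)}|G|^{O(1)}$-time algorithm for \textsc{subset dfvs}. The factor $\log^* k$ arises because nested calls of \textsc{Clear} start their searches from scratch. A terminal or a solution arc may therefore be paid for once at each depth. A version of Lemma~\ref{lem:search} in which a search inherits the progress of the enclosing search might remove this factor.

\end{document}
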